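\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\fg}{\mathfrak g}
\newcommand{\Vb}{\overline V}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}
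\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Teich}{Teich}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Br}{Br}

\title{Rigidity of period maps on arbitrary finite covers of moduli space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix $K\ge1$ and let $g$ be sufficiently large in terms of $K$. We classify, up to isogeny, the holomorphic maps from an arbitrary finite unramified cover of $\cM_{g,n}$ to $\cA_h$ for $h\le Kg$. Apart from constant factors, they all come from Jacobians of covers of the curve branched only at the marked points. The genus bound depends neither on $n$ nor on the cover.

In particular, the smallest dimension of a varying family of abelian varieties over a finite cover of $\cM_g$ is $g-1$. Below dimension $2g-2$ the only such families are the Jacobian and the classical Prym varieties, up to isogeny and constant factors. As an application, we show that in large genus a conjecture of Zhong on the moduli space of triple covers holds up to isogeny, and that the isogeny cannot be removed.
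\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Write $\cM_{g,n}$ for the moduli space of smooth genus-$g$ curves with $n$ marked points, and $\cA_h$ for the moduli space of principally polarized abelian varieties of dimension $h$. Both are regarded as complex orbifolds, and finite covers of them are always connected and unramified.

By a theorem of Farb \cite{Farb}, for $g\ge3$ and $h\le g$ the only nonconstant holomorphic map $\cM_{g,n}\to\cA_h$ is the period map $X\mapsto\Jac(X)$. Morris \cite{Morris} extended the classification to $h\le2g-1$. New maps appear on finite covers. Serv\'an \cite{Servan} characterized the Prym map on the moduli space of unbranched double covers in the range $h\le g-1$. Zhong \cite{Zhong} characterized the period map on the moduli space $R_g^{(3)}$ of unbranched cyclic triple covers in the range $h\le g$, and made a conjecture for the range $h<2g-2$.

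Each of these theorems concerns one explicit group, and uses generators and relations to classify its small representations; see also \cite{KSZZ}. Farb \cite[Section~1]{FarbSurvey} proposed looking for rigidity theorems valid on all finite covers, and McMullen asked whether every period map on $\cM_g$ comes from a covering construction (see \cite[Section~1.3]{Morris}). In this paper, we prove such a theorem for all finite covers at once, in any linear range of dimensions.

The covering construction is the following. Let $Y\to X$ be a Galois cover with finite group $G$, branched only at the marked points of $X$, and let $U$ be a rational representation of $G$. There is an abelian variety $P_U$, defined up to isogeny, with
\[H_1(P_U;\QQ)=H_1(Y;\QQ)\otimes_GU,\qquad \dim P_U\ge(g-1)\dim U.\]
As $X$ varies, the $P_U$ form a family over a finite cover of $\cM_{g,n}$. The trivial character gives $\Jac(X)$, and the sign character of a double cover gives its Prym variety.

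\begin{maintheorem}[Theorem~\ref{thm: main}]\label{thm: A}
For every $K\ge1$ there is $g_0(K)$ with the following property. Let $g\ge g_0(K)$, $n\ge0$ and $h\le Kg$. Let $M$ be any finite cover of $\cM_{g,n}$, and let
\[F\colon M\longrightarrow\cA_h\]
be holomorphic. Then, over a further finite cover, the family defined by $F$ is isogenous to the product of a family $P_U$ and a constant abelian variety.
\end{maintheorem}

The cover $M$ is not assumed to be a congruence cover, and there is no bound on its degree. In the smallest dimensions the theorem reads as follows.

\begin{maintheorem}[Corollary~\ref{cor: small}]\label{thm: B}
Let $g\ge g_0(2)$, let $M$ be any finite cover of $\cM_g$, and let $F\colon M\to\cA_h$ be holomorphic and nonconstant. Then $h\ge g-1$. If $h<2g-2$, then up to isogeny and a constant factor, $F$ is either the Jacobian or the Prym variety of an unbranched double cover. The second case occurs only if $\pi_1^{\mathrm{orb}}(M)$ fixes a nonzero class in $H^1(S_g;\ZZ/2\ZZ)$.
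\end{maintheorem}

Zhong \cite[Remark~1.1]{Zhong} conjectured that for $g<h<2g-2$, every nonconstant holomorphic map $R_g^{(3)}\to\cA_h$ is the product of the period map with a constant. Theorem~\ref{thm: B} proves this up to isogeny in large genus, with any odd prime in place of $3$. The isogeny is needed already for $h=g+1$; see Remark~\ref{rmk: isogeny}.

\begin{remark}
The number $g_0(K)$ comes from a compactness argument, and we do not estimate it. Theorem~\ref{thm: A} therefore does not recover the results above in small genus. It also leaves McMullen's question open when $h/g$ is unbounded.
\end{remark}

We now describe the proof. Let $V$ be the rational homology of the family. Each subsurface $X$ determines a subspace $V_X\subset V$, the part of $V$ moved by mapping classes supported in $X$. The problem is to reconstruct $U$ from these subspaces.

The analytic input is an obstruction to extending holomorphic functions off a boundary divisor (Lemma~\ref{lem: obstruction}). Its first-order case is the mechanism behind Keel's theorem \cite{Keel} that the relative dualizing sheaf of the universal curve is not semiample in characteristic zero. We add a second-order case. The obstruction shows that every genus-$6$ subsurface acts nontrivially on $V$. It also gives property (T) in large genus, which we need as a tool and prove in full.

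Next we average over the cosets of the finite-index subgroup. A dimension count shows that, with high probability, the subspaces $V_X$ are arranged like the homology groups of a local system. Property (T) makes this exact on one subsurface, and a theorem of Landesman--Litt \cite{LL} shows that the local system has finite monodromy. We obtain a smaller subsurface on which the family is a power of the Jacobian. Pinching curves inside it produces normal functions on the rest of the surface. The vanishing of their contracted cup product, which is the condition governing bi-affine representations in \cite[Section~2.1]{Zhong}, identifies the family there with some $P_U$. These identifications glue by a theorem of Landesman--Litt--Sawin \cite{LLS}.

\smallskip
\noindent\textbf{Outline.} Section~\ref{sec: 2} contains the obstruction lemma and its two consequences. In Section~\ref{sec: 3}, we construct the local system on a subsurface. In Section~\ref{sec: 4}, we pass to the whole surface and prove Theorems~\ref{thm: A} and~\ref{thm: B}.

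\section{Holomorphic functions near the boundary of moduli space}\label{sec: 2}

In this section, we fix notation and prove the results that require no bound on $h$.

\subsection{Preliminaries}

Let $S$ be a closed oriented surface of genus $g$ with $n$ marked points, and let $\Mod(S)$ be its pure mapping class group. Subsurfaces are compact and are taken up to isotopy. For a subsurface $X$, let $X^c$ be the closure of its complement and let $\Mod(X)$ be the group of mapping classes supported in $X$. Let $\Teich(X)$ be the Teichm\"uller space of the surface obtained by collapsing each boundary circle of $X$ to a marked point, called a \emph{node}. A \emph{tail} is a connected subsurface with one boundary circle and no marked points.

\begin{lemma}\label{lem: connected}
In a connected surface of genus at least $2k+1$, any two tails of genus $k$ are joined by a sequence of tails of genus $k$ in which consecutive terms are disjoint.
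\end{lemma}

\begin{proof}
Fix such a tail $T$, a tail $T^+\supset T$ of genus $k+1$, and a genus-$k$ tail $T'$ disjoint from $T^+$. The standard Dehn twist generators \cite[Section~4.4]{Primer} can be chosen so that each is supported in $T^c$ or in $T^+$. Each then fixes $T$ or $T'$, and so preserves the component of $T$ in the disjointness graph. Since the mapping class group is transitive on vertices, the graph is connected.
\end{proof}

We consider representations of finite-index subgroups up to further restriction to finite-index subgroups. The words \emph{isomorphic}, \emph{equivariant} and \emph{trivial} are used in this sense. Thus a representation is trivial if its image is finite.

\begin{definition}
A \emph{family} on $S$ consists of a symplectic $\QQ$-vector space $(V,\omega)$, a finite-index subgroup $\Gamma\subset\Mod(S)$, a homomorphism $\rho\colon\Gamma\to\Sp(V)$ preserving a lattice, and a $\rho$-equivariant holomorphic map $t\mapsto E_t$ from $\Teich(S)$ to the Siegel space of positive Lagrangians in $V_\CC$.
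\end{definition}

We shrink $\Gamma$ so that it is normal and torsion-free and $\rho(\Gamma)$ lies in a neat arithmetic group. By Borel \cite{Borel} a family is algebraic. By Deligne \cite[Section~4]{Deligne}, $\rho$ is semisimple, its Zariski closure has semisimple Lie algebra, and its isotypic components are subfamilies. The map $E_t$ is constant if and only if $\rho$ is trivial.

For a subsurface $X$, put $\Gamma_X=\Gamma\cap\Mod(X)$. Let $\fg_X$ be the Lie algebra of the Zariski closure of $\rho(\Gamma_X)$, and define
\[V_X=\fg_XV.\]
Then $X\subset X'$ implies $V_X\subset V_{X'}$. Let $\Vb_X$ be the direct sum of the nontrivial composition factors of $V$ as a representation of $\Gamma_X$.

We use the following consequences of the nilpotent orbit theorem \cite{Schmid}.
\begin{enumerate}
\item[(D1)] For a simple closed curve $\gamma$ and sufficiently divisible $m$, we have $\rho(T_\gamma^m)=1+mN_\gamma$, where $N_\gamma^2=0$ and $\omega(v,N_\gamma v)\ge0$ (with a fixed sign convention). For a multicurve $\sigma$, the subspace $W_\sigma=\sum_{\gamma\in\sigma}\im N_\gamma$ is isotropic. The stabilizer of $\sigma$ preserves a definite form on $V/W_\sigma^\perp$, so it acts trivially on this space and on $W_\sigma$.
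\item[(D2)] Let $W=W_\sigma$. The subspace $E_t+W_\CC$ is invariant under powers of the twists about the curves of $\sigma$. It extends holomorphically, in roots of the plumbing parameters, to the strata where some of these curves are pinched. So does
\[E'_t=\big((E_t+W_\CC)\cap W_\CC^\perp\big)/W_\CC,\]
which lies in the Siegel space of $W^\perp/W$. On the stratum of $\sigma$, it makes $W^\perp/W$ a family on each component $X$ of $S\setminus\sigma$. In particular, $W^\perp/W$ is the direct sum of $\Vb_X$ and a trivial representation of $\Gamma_X$.
\item[(D3)] If $\delta$ is disjoint from $\sigma$ and $T_\delta$ acts trivially on $W_\sigma^\perp/W_\sigma$, then $W_\delta\subset W_\sigma$. Indeed, the semidefinite form $\omega(v,N_\delta v)$ vanishes on $W_\sigma^\perp$, so $N_\delta W_\sigma^\perp=0$.
\end{enumerate}

A \emph{coefficient system} on $S$ is a $\QQ$-local system $U$ with finite monodromy group $G$ on the complement of the marked points. If $\widetilde S\to S$ is the corresponding branched $G$-cover, put
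\[H(S,U)=H_1(\widetilde S;\QQ)\otimes_GU.\]
This is the homology of the family $P_U$, and an Euler characteristic count gives
\begin{equation}\label{eq: dimension}
\dim H(S,U)\ge(2g-2)\rk U.
\end{equation}
For a subsurface $X$, we define $H(X,U)$ by collapsing its boundary circles. The nontrivial composition factors of $H(S,U)$ under $\Mod(X)$ are those of $H(X,U)$.

\begin{theorem}[Landesman--Litt {\cite[Theorem~1.2.1]{LL}}]\label{thm: LL}
A complex local system of rank less than $\sqrt{g+1}$ on a punctured surface of genus $g$, whose isomorphism class has finite orbit under the mapping class group, has finite monodromy.
\end{theorem}

\begin{theorem}[Landesman--Litt--Sawin {\cite[Theorem~1.3]{LLS}}]\label{thm: LLS}
Let $\widetilde S\to S$ be a connected $G$-cover branched only at the marked points, and let $\bar r$ be the largest dimension of an irreducible complex representation of $G$. If $g>2\bar r^2+2$, then the identity component of the Zariski closure of the monodromy on $H_1(\widetilde S;\CC)$ is the commutator subgroup of the centralizer of $G$ in the symplectic group.
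\end{theorem}

Thus the multiplicity spaces of the irreducible representations of $G$ are irreducible, nontrivial and pairwise non-isomorphic. Since finite subgroups of $\GL_r(\QQ)$ have order bounded in terms of $r$, we obtain the following.

\begin{corollary}\label{cor: faithful}
Let $U,U'$ be coefficient systems of rank at most $r$ on a surface $S$ whose genus is large in terms of $r$. Then $H(S,U)$ is semisimple with no trivial constituent, and every equivariant map $H(S,U)\to H(S,U')$ is induced by a unique map $U\to U'$.
\end{corollary}

The next lemma is an argument of Dunfield--Thurston \cite[Section~6]{DT}.

\begin{lemma}\label{lem: DT}
Given $r$ and $k$, every coefficient system of rank at most $r$ on a tail of sufficiently large genus is trivial on some subtail of genus $k$.
\end{lemma}

\begin{proof}
The monodromy group $G$ has bounded order. Given $|G|+1$ handles $(a_i,b_i)$, two of the products $a_1\cdots a_i$ agree in $G$. Hence some nonseparating simple curve $a_{i+1}\cdots a_j$ has trivial monodromy. Doing this in disjoint subtails gives $|G|+1$ new handles in which every $a_i$ is trivial. Now some $b_{i+1}\cdots b_j$ is trivial, and together with $a_j$ it spans a trivial handle. Join $k$ disjoint trivial handles by arcs.
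\end{proof}

\subsection{An obstruction lemma}

Let $T\subset S$ be a connected subsurface with one boundary circle, such that $T^c$ has genus at least $2$. Let $\Br(T)$ be the kernel of the map from $\Mod(T)$ to the mapping class group of the closed unmarked surface of the same genus. If $T$ has odd genus and one marked point, call $s\in\Teich(T)$ \emph{symmetric} if the curve has a fixed-point-free involution exchanging the node and the marked point.

\begin{lemma}\label{lem: obstruction}
Let $f$ be a holomorphic function on $\Teich(S)$ that is invariant under a power of the twist about $\partial T$ and extends holomorphically to the stratum $\Teich(T)\times\Teich(T^c)$. Let $f_0$ be its boundary value.
\begin{enumerate}
\item Suppose that $T$ has odd genus at least $3$ and one marked point, and that $f$ is invariant under a finite-index subgroup of $\Br(T)$. Then for symmetric $s$, the function $f_0(s,\cdot)$ does not depend on the position of the node.
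\item Suppose that $T$ is a tail of genus $6$, and that $f$ is invariant under a finite-index subgroup of $\Mod(T)$. Then $f_0$ is constant.
\end{enumerate}
\end{lemma}

\begin{proof}
We use three families of curves $C_y$, each parametrized by a compact curve $Y$ of genus at least $2$, and each with an integer $m$.
\begin{enumerate}
\item[(a)] $Y$ has a free involution $\sigma$, and $C_y=Y$ with node $y$ and marked point $\sigma y$. Here $m=1$.
\item[(b)] $Y$ has genus $6$, and $C_y=Y$ with node $y$. Here $m=1$.
\item[(c)] $Y_0$ has genus $3$ and a free involution $\sigma$. The curve $C_y$ is a double cover of $Y_0$ branched at $y$ and $\sigma y$, with node over $y$. These curves have genus $6$, and form a family over an unramified cover $Y$ of $Y_0$ \cite{Kodaira}. Here $m=2$.
\end{enumerate}
In each case a local coordinate $u$ on $Y$ gives a local coordinate $z$ on $C_y$ at the node, with
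\[z^m=u-u(y).\]

Fix a point of $\Teich(T^c)$, given by a curve $C$, and a local coordinate $w$ at its node. By compactness, $f_0$ is constant along a lift of $Y$ to $\Teich(T)$. We may therefore average $f$ over the preimage in $\Mod(T)$ of the monodromy group of the family, without changing these values. The differential of $f_0$ along $\Teich(T^c)$ is a quadratic differential $\varphi(w)dw^2$ on $C$, independent of $y$. We claim that
\[\lambda=\operatorname{Res}_{w=0}w^{1-m}\varphi(w)\,dw\]
vanishes.

Plumb $C_y$ to $C$ by $zw=q$. The value of $f$ on the resulting curve is holomorphic in $(y,q)$, including at $q=0$. Let $F_u(y)$ be its coefficient of $q^m$. For $m=2$ this does not depend on the sign of $z$. Another coordinate $\tilde u$ gives
\[\tilde z=c^{1/m}\Big(z+\frac amz^{m+1}+\cdots\Big),\qquad c=\frac{d\tilde u}{du}(y),\qquad a\,du=\tfrac12\,d\log c.\]
The factor $c^{1/m}$ rescales $q$. Join $z$ to $c^{-1/m}\tilde z$ by a linear path of coordinates. The Kodaira--Spencer class of the resulting path of plumbed curves is the vector field
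\[\Big(\frac amz^{m+1}+O(z^{m+2})\Big)\partial_z=-\Big(\frac amq^mw^{1-m}+O(q^{m+1})\Big)\partial_w\]
on a fixed circle $|w|=\text{const}$. On that circle, the quadratic differential $df$ is $\varphi(w)dw^2+O(q)$. Pairing the two and integrating along the path gives
\[F_{\tilde u}\,d\tilde u-F_u\,du=\kappa\lambda\,d\log\frac{d\tilde u}{du},\]
where $\kappa$ is a nonzero constant. If $\lambda\neq0$, the forms $F_u\,du/\kappa\lambda$ define a holomorphic connection on the tangent bundle of $Y$. This is impossible, since that bundle has nonzero degree. The claim follows.

For $m=1$, the number $\lambda$ is, up to a constant, the derivative of $f_0$ as the node moves on $C$. Thus family (a) proves (1).

For (2), recall that $\cM_k$ has a projective compactification with boundary of codimension $2$ when $k\ge3$, namely the Satake compactification. Hence any two points of a finite cover of $\cM_{k,1}$ lie on a connected complete subvariety, and $f_0$ is constant along $\Teich(T)$. By family (b), $f_0$ does not depend on the position of the node, and so neither does $\varphi$. By family (c), $\varphi$ vanishes at the node. The node is arbitrary, so $\varphi=0$.
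\end{proof}

\subsection{Every tail acts nontrivially}

\begin{proposition}\label{prop: active}
Let $g\ge13$ and let $V$ be a nonconstant family on $S$. Then $\Vb_T\ne0$ for every tail $T$ of genus at least $6$. Moreover, every nontrivial irreducible constituent of $V_\CC$ has dimension at least $g/6$.
\end{proposition}

\begin{proof}
Suppose that $\Vb_T=0$ for a tail of genus $6$, and put $W=W_{\partial T}$. Then $\Gamma_T$ acts trivially on $W^\perp/W$, so Lemma~\ref{lem: obstruction}(2) applies to the coordinates of $E'_t$. Hence $E'_t$ is constant on the stratum, and $\Vb_{T^c}=0$. In particular, $\Vb_{T'}=0$ for every tail $T'$ disjoint from $T$. By Lemma~\ref{lem: connected}, these conclusions hold for every tail of genus $6$.

Let $\overline M$ be the normalization of $\overline\cM_{g,n}$ in $\Teich(S)/\Gamma$. By Borel's extension theorem \cite{Borel}, the period map extends to a morphism from $\overline M$ to the Satake compactification, given on boundary strata by the maps $E'_t$. Let $L$ be the pullback of an ample line bundle, and let
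\[j\colon\overline\cM_{g-6,n+1}\longrightarrow\overline\cM_{g,n}\]
attach a fixed smooth curve of genus $6$. We have shown that every component of the preimage of the image of $j$ is contracted. So $j^*$ kills the class of the norm of $L$.

The map $j^*$ is injective on rational divisor classes. Indeed, it sends the elements of the basis of $\lambda$, $\psi$ and boundary classes \cite{AC} to nonzero combinations of pairwise disjoint sets of basis elements. Thus the norm of $L$ is numerically trivial. As $L$ is nef, it has degree zero on every curve, and the period map is constant. This is a contradiction.

For the second statement, apply the first to an isotypic component of $V$. For each of $\lfloor g/6\rfloor$ disjoint tails $T$ of genus $6$, the algebra $\fg_T$ has non-solvable image on this component. The same then holds on each of its complex constituents, since these are Galois conjugate. So each constituent carries $\lfloor g/6\rfloor$ commuting nonzero semisimple Lie algebras, and its dimension exceeds $\lfloor g/6\rfloor$.
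\end{proof}

\subsection{Property (T) in large genus}

\begin{proposition}\label{prop: T}
The mapping class group of a tail of genus $k\ge13$ has property \textup{(T)}.
\end{proposition}

The passage from almost invariant vectors to holomorphic cocycles goes back to Mok \cite{Mok} and Korevaar--Schoen \cite{KS}. The use of bounded primitives in Step~2 follows Gromov \cite{Gromov}.

\begin{proof}
Let $\mathcal C\to\mathcal N$ be the universal curve over the level-$3$ cover of $\cM_k$, and put $d=3k-3$. Let $\mathcal N^*\subset\PP^L$ be a projective compactification of $\mathcal N$ whose boundary has codimension at least $2$.

\step{Step 1: Equivariant holomorphic maps are constant.}
Let $f\colon\Teich(S_{k,1})\to\cH$ be a holomorphic map to a complex Hilbert space, equivariant for an affine action of a finite-index subgroup of $\Mod(S_{k,1})$ with unitary linear part. We show that $f$ is constant. By inducing, we may assume that the whole group acts. The form $\omega_f=i\langle df\wedge df\rangle$ is then a closed semipositive $(1,1)$-form on $\cM_{k,1}$.

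First, $\omega_f$ has locally finite mass on $\overline\cM_{k,1}$. To see this, combine a finite map $\mathcal N^*\to\PP^d$ with a rational function to obtain a generically finite rational map $\mu\colon\mathcal C\dashrightarrow\PP^d\times\PP^1$. Its graph is proper over the complement of a subvariety of codimension $2$. The closed positive current $\mu_*\omega_f$ extends across this subvariety \cite{Harvey}. Its pullback is a closed positive current on any compactification, and it dominates $\omega_f$ on a Zariski open set.

Let $T$ be a tail of genus $6$. Write the linear part of the twist about $\partial T$ as $e^{2\pi i\Theta}$, with $\Theta$ self-adjoint and with spectral measure on $[0,1)$. Let $\Pi$ be the projection onto $\ker\Theta$. In plumbing coordinates $(t,q)$ we have a Laurent expansion
\[df=q^\Theta\sum_{j\in\ZZ}q^j\Big(A_j(t)+B_j(t)\frac{dq}q\Big),\qquad (\Theta+j)A_j=dB_j,\]
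where the $A_j$ are $1$-forms in $t$. Finite mass gives $B_j=0$ for $j<0$, and $\Pi B_0=0$. Hence $A_j=0$ for $j<0$. So $\Pi f$ extends holomorphically to the stratum, while $q\partial_qf$ and $(1-\Pi)\partial_tf$ tend to zero in norm, locally uniformly, as $q\to0$.

Fix a tangent vector $\xi$ to $\Teich(T^c)$. The derivative $\xi(\Pi f)$ on the stratum is a holomorphic map $\Teich(T)\to\cH$, equivariant for the linear action of $\Mod(T)$. Its norm is plurisubharmonic on $\cM_{6,1}$, hence constant. So the map is constant, and its value $v$ is $\Mod(T)$-invariant. Since $\Mod(T)$ is perfect, the function $\langle f,v\rangle$ is $\Mod(T)$-invariant. Lemma~\ref{lem: obstruction}(2) gives $\|v\|^2=\xi\langle f,v\rangle=0$.

Represent a class in $H_2(\Mod(T^c);\RR)$ by a compact smooth family of curves with a local coordinate at the node, and plumb these to a fixed curve with parameter $q$. The integral of $\omega_f$ over the resulting cycle is independent of $q$. By the last two paragraphs it tends to zero with $q$. These classes span $H_2(\Mod(S_{k,1});\RR)$ by Harer stability \cite{Harer}, so $\omega_f$ is exact. It therefore vanishes on every complete curve in $\cM_{k,1}$. Such curves pass through a general point in a general direction, so $f$ is constant.

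\step{Step 2: The group $\pi_1(\mathcal N)$ has property (T).}
Let $\omega_0$ be the Fubini--Study form. Choose sections $s_i$ of some $\mathcal O(e)$ that cut out the boundary of $\mathcal N^*$, scaled so that $\ell=-\log\sum|s_i|^2$ is large everywhere. Then
\[\omega_1=\omega_0-dd^c\log\ell\ \ge\ \tfrac12\omega_0+d\log\ell\wedge d^c\log\ell.\]
So $\omega_1$ is a complete K\"ahler metric on $\mathcal N$, and $d^c\log\ell$ is bounded. Truncating the potential shows that its volume is at most that of $\omega_0$. A general linear subspace of codimension $d-1$ misses the boundary. Hence $\omega_0^{d-1}$ is cohomologous on $\PP^L$ to a form $\eta$ that vanishes near the boundary, and on $\mathcal N$ we have
\[\omega_1^{d-1}=\eta+d\zeta,\]
with $\eta$ compactly supported and $\zeta$ bounded for $\omega_1$.

Suppose that a unitary representation has almost invariant vectors but no invariant vector. As the metric is complete and of finite volume, $0$ lies in the spectrum of the Laplacian on sections of the associated flat bundle, and is not an eigenvalue. Choose $f_j$ in the spectral subspace of $(0,1/j]$ such that $\theta_j=\partial f_j$ has norm $1$. By the K\"ahler identities, $\theta_j$ lies in the corresponding spectral subspace of $1$-forms, so $\|d\theta_j\|\to0$. Stokes' theorem on a complete manifold gives
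\[\int i\langle\theta_j\wedge\theta_j\rangle\wedge\eta=\int i\langle\theta_j\wedge\theta_j\rangle\wedge\omega_1^{d-1}+o(1),\]
and the integral on the right is a positive constant. Elliptic estimates bound all derivatives of the $\theta_j$ on compact sets. Their ultralimit is therefore a nonzero closed $(1,0)$-form with values in the ultrapower of the representation. Its primitive, pulled back to $\Teich(S_{k,1})$, contradicts Step~1.

\step{Step 3: The group $G=\pi_1(\mathcal C)$ has property (T).}
Otherwise, by Shalom \cite[Theorem~6.1]{Shalom}, some unitary representation $\cH$ has a cocycle $b$ that is nonzero in reduced cohomology. Let $\pi\subset G$ be the fundamental group of the fiber. The component of $b$ in $\cH^\pi$ vanishes on $\pi$, because $H_1(\pi;\RR)$ has no nonzero invariant quadratic form. By Step~2 this component is a coboundary. So we may assume $\cH^\pi=0$. Then a cocycle on $G$ is determined by its restriction to $\pi$.

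Let $D\subset\mathcal N$ be a smooth complete intersection curve missing the boundary, and let $\mathcal C_D$ be the compact K\"ahler surface over it. By the Lefschetz theorem, $\pi_1(\mathcal C_D)\to G$ is surjective. Its kernel commutes with $\pi$, so every cocycle of $\pi_1(\mathcal C_D)$ in $\cH$ descends to $G$. The harmonic representative of $b$ on $\mathcal C_D$ is the sum of a closed holomorphic form and a closed antiholomorphic form. If either vanishes on one fiber, then its cocycle vanishes on $\pi$, so it is exact and hence zero. Replacing $b$ by the cocycle of a nonzero summand, and conjugating $\cH$ if necessary, we may assume that one fiber admits a nonconstant holomorphic map from its universal cover to $\cH$ that is equivariant for $b|_\pi$.

Call a fiber \emph{good} if it admits an equivariant holomorphic map. The map is unique, since $\cH^\pi=0$. If one fiber over $D$ is good, then the antiholomorphic part of the harmonic representative vanishes on it, and hence on $\mathcal C_D$. So all fibers over $D$ are good, and their maps vary holomorphically along $D$. Any two points of $\mathcal N$ lie on such a curve $D$, so we obtain a $G$-equivariant map $f\colon\Teich(S_{k,1})\to\cH$. A general finite linear projection of $\mathcal N^*$ gives local coordinates, near any given point, whose coordinate lines lie on such curves. By Hartogs' theorem $f$ is holomorphic. This contradicts Step~1.

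Finally, the mapping class group of the tail is a perfect central extension of $\Mod(S_{k,1})$. It has property (T) by \cite[Theorem~1.7.11]{BHV}.
\end{proof}

\section{Constructing a local system on a subsurface}\label{sec: 3}

For the rest of the paper, fix an integer $K\ge1$ and let $V$ be a family with $\dim V\le2Kg$. Choose constants depending only on $K$ as follows.
\begin{itemize}
\item $k_0\ge150K$ is odd, and Corollary~\ref{cor: faithful} holds for $r=2K$ in genus at least $k_0$.
\item $k_1=3k_0+1$.
\item $k_2\ge\max\{k_1,(12K)^2\}$, and Lemma~\ref{lem: DT} holds in genus $k_2$ for $r=12K$ and $k=k_1$.
\end{itemize}

\begin{definition}
A tail $T$ of genus $k_1$ is \emph{neutral} if $\Vb_T$ is a direct sum of copies of the standard representation $H_1(T;\QQ)$.
\end{definition}

The main result of this section is the following.

\begin{theorem}\label{thm: neutral}
If $g$ is sufficiently large in terms of $K$, then $S$ contains a neutral tail.
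\end{theorem}

\subsection{Orthogonality}

\begin{lemma}\label{lem: orthogonal}
Let $T$ be a tail of genus $k$, with $k_0\le k\le g/2$. Then $V_T\perp V_{T^c}$, or equivalently $\fg_{T^c}V_T=0$. Moreover, $\Vb_T\cong V_T/(V_T\cap V_T^\perp)$.
\end{lemma}

\begin{proof}
Let $W=W_{\partial T}$. The complex constituents of $W^\perp/W$ under $\Gamma_T\times\Gamma_{T^c}$ are tensor products. If both factors were nontrivial, Proposition~\ref{prop: active} would give dimension at least $k(g-k)/36>2Kg$. Thus there is an orthogonal decomposition
\[W^\perp/W=\Vb_T\oplus\Vb_{T^c}\oplus V_0,\]
in which $\Gamma_T$ acts only on the first summand and $\Gamma_{T^c}$ only on the second.

By (D1), both $V_T$ and $V_{T^c}$ lie in $W^\perp$. By Proposition~\ref{prop: T}, $\fg_T$ is perfect. So $V_T=\fg_TV_T$, and the image of $V_T$ in $W^\perp/W$ is $\Vb_T$. For $\xi\in\fg_{T^c}$, the composition of $\xi\colon V\to W^\perp$ with the projection to $\Vb_T$ is $\fg_T$-equivariant and factors through the trivial module $V/W^\perp$. Hence it is zero. Both claims follow.
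\end{proof}

\subsection{Flux across arcs}

Suppose that Theorem~\ref{thm: neutral} fails, and fix a sequence of counterexamples with $g\to\infty$. All statements below concern sufficiently late terms of a subsequence.

Given finitely many subsurfaces $X$ and an element $\psi\in\Mod(S)$, the configuration of subspaces $V_{\psi X}$ depends, up to isomorphism, only on the class of $\psi$ in the finite set
\[\Omega=\Gamma\backslash\Mod(S).\]
We choose this class uniformly at random and omit $\psi$ from the notation. The law of the configuration then depends only on the $\Mod(S)$-orbit of the collection of subsurfaces.

Choose a tail $B$ of genus $b<g$ that maximizes $\EE\dim V_B-5Kb$. Comparison with $b=0$ gives $b\le2g/5$. If $T$ is a tail of fixed genus $j$ disjoint from $B$, then $B\cup T$ lies in a tail of genus $b+j$, so
\begin{equation}\label{eq: linear}
d(j):=\EE\dim\big((V_T+V_B)/V_B\big)\le5Kj.
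\end{equation}

An embedding of a compact oriented surface in $S$ is \emph{generic} if it avoids $B$ and the marked points and has connected complement. A fixed surface without closed components has generic embeddings for large $g$, and any two of them differ by an element of $\Mod(B^c)$. All surfaces below are embedded generically. If $Y\sqcup Y'$ is generically embedded, then by this uniqueness $Y$ lies in a tail of genus between $k_0$ and $g/2$ that is disjoint from $Y'$ and $B$. Lemma~\ref{lem: orthogonal} then gives
\begin{equation}\label{eq: disjoint}
V_Y\perp V_{Y'}+V_B.
\end{equation}

A \emph{slit surface} $(X,a)$ is a surface without closed components together with a properly embedded arc. An \emph{enlargement} of it is a slit surface $(X',a')$ such that $X\subset X'$, $a'\cap X=a$, and every component of $X'\setminus X$ meets $\partial X'$. Up to homeomorphism, a connected enlargement is obtained by successively attaching bands away from the ends of $a$. We write $X'\setminus a'$ for the complement of an open regular neighborhood of $a'$, and put
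\[u(X,X')=\lim_{g\to\infty}\EE\dim\im\big(V_X\to V/(V_B+V_{X'\setminus a'})\big).\]
By \eqref{eq: linear} and a diagonal argument, we may assume that all these limits exist, as do those of the $d(j)$. The number $u(X,X')$ is nondecreasing in $X$ and nonincreasing in $X'$. Define
\[u=\sup_{(X,a)}\ \inf_{X'}\ u(X,X').\]
Every slit surface can be enlarged to a tail of any large genus $j$ with a nonseparating arc, whose complement contains a tail of genus $j-1$. Therefore
\[u\le\liminf_{j\to\infty}\big(d(j)-d(j-1)\big)\le5K.\]

Fix a tail $\Sigma$ of genus $k_2$ and a finite set $P\subset\partial\Sigma$. An \emph{arc} is a proper simple arc in $\Sigma$ joining two distinct points of $P$, up to isotopy fixing its ends. Arcs parallel to the boundary are allowed. A \emph{forest} is a set of arcs with disjoint interiors whose union contains no cycle. Let $\Sigma\subset X\subset X'$ be obtained by attaching bands away from $P$. For a forest $A$ and an arc $a$, define
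\[K_A=V_B+V_{X'\setminus A},\qquad U_a=V_X/(V_X\cap K_a).\]
We call the quotient map $F_a\colon V_X\to U_a$ the \emph{flux} across $a$.

\begin{proposition}\label{prop: flux}
Let $\mathcal S$ be a finite set of arcs and let $\varepsilon>0$. There are $X\subset X'$ as above such that $\EE\dim U_a\le6K$ for $a\in\mathcal S$, and such that with probability at least $1-\varepsilon$ the following hold for every forest $A\subset\mathcal S$.
\begin{enumerate}
\item If $v\in V_X$ and $F_a(v)=0$ for all $a\in A$, then $v\in K_A$.
\item For each $a\in A$, the subspace $V_{X\setminus(A-a)}$ maps onto $U_a$. In particular, $V_X\to\bigoplus_{a\in A}U_a$ is surjective.
\end{enumerate}
\end{proposition}

\begin{proof}
We first explain the role of the forest condition. Let $Y$ be obtained from $\Sigma$ by attaching bands away from $P$, and let $a\in A$. Starting from an end of $a$, follow the boundary of $Y\setminus(A-a)$ in either direction. Since $A$ has no cycle and its vertices lie on $\partial Y$, we meet $\partial Y\setminus P$ before returning to an end of $a$. For the same reason every boundary circle meets $\partial Y\setminus P$. So the bands of any enlargement of the slit surface $(Y\setminus(A-a),a)$ can be slid onto $\partial Y\setminus P$. In other words, every such enlargement is realized by attaching bands to $Y$ away from $P$.

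Let $\delta>0$. Choose a connected slit surface $X_*$ such that $u(X_*,Y)>u-\delta$ for all of its enlargements $Y$. It is obtained from a neighborhood of its arc by attaching bands. So we can choose $X$ such that, for all $a\in A\subset\mathcal S$, the slit surface $(X\setminus(A-a),a)$ is an enlargement of a copy of $X_*$.

Order each forest as $A=\{a_1,\dots,a_m\}$. We choose $X=X_0\subset X_1\subset\cdots\subset X_{|\mathcal S|}=X'$ inductively. Writing $Y_i=X_i\setminus\{a_1,\dots,a_i\}$, we require that for every forest
\[\EE\dim\im\big(V_{Y_{i-1}}\to V/(V_B+V_{Y_i})\big)<u+\delta.\]
This is possible by the definition of $u$, applied to the slit surface $(Y_{i-1},a_i)$. The bands attached for the other forests do no harm, by monotonicity.

Fix $A$, and put
\[D=\dim V_X/(V_X\cap K_A),\qquad r_a=\dim U_a,\qquad d_a=\dim F_a(V_{X\setminus(A-a)}).\]
Summing the last inequality over $i$ gives $\EE D<m(u+\delta)$, and the case of a single arc gives $\EE r_a<u+\delta$. The choice of $X$ gives $\EE d_a>u-\delta$. On the other hand, $F_{a'}$ kills $V_{X\setminus(A-a)}$ for $a'\ne a$, so we always have
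\[d_a\le r_a,\qquad \sum_{a\in A}d_a\le\dim\im\Big(V_X\to\bigoplus_{a\in A}U_a\Big)\le D.\]
These quantities are integers. So all the inequalities are equalities with probability at least $1-4m\delta$, and this gives (1) and (2). Take $\delta$ small.
\end{proof}

\subsection{From flux to a local system}

A \emph{polygon} is a disc in $\Sigma$ bounded by a cycle of at least three arcs, with distinct vertices. A \emph{decomposition} $\tau$ is a set of arcs with disjoint interiors that cuts $\Sigma$ into polygons. We include in $\tau$ the boundary arcs joining consecutive points of $P$, and fix one of these, $a_0$. Suppose that the conclusions of Proposition~\ref{prop: flux} hold for all the arcs under consideration.

Let $\Delta$ be a polygon with sides $a_1,\dots,a_m$. Any $m-1$ of the sides form a forest $A$, and $X'\setminus A$ can be isotoped off $\Delta$. By (1), the flux across the remaining side, or across a diagonal, is determined by the fluxes across $A$. By (2), the latter are independent. Hence each $U_{a_i}$ maps isomorphically onto
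\[U_\Delta=\operatorname{coker}\Big(V_X\longrightarrow\bigoplus_{i=1}^mU_{a_i}\Big).\]
Orient the arcs, and identify $U_a$ with $U_\Delta$ by this map or by its negative, according as $\Delta$ lies to the left or to the right of $a$. These identifications define a local system $U$ on the dual graph of $\tau$, and hence on $\Sigma$. It is \emph{framed}, in the sense that its fiber along $a_0$ is identified with $U_{a_0}$.

A vector $v\in V_\Sigma$ has zero flux across every arc parallel to the boundary. By the definition of $U_\Delta$, its fluxes across the interior arcs of $\tau$ form a $1$-cycle on the dual graph. This defines a linear map
\[\Phi\colon V_\Sigma\longrightarrow H_1(\Sigma;U).\]

If a diagonal $c$ divides $\Delta$ into $\Delta'$ and $\Delta''$, then the relation among the fluxes across $\partial\Delta$ is obtained by eliminating $F_c$ from the relations for $\Delta'$ and $\Delta''$. Therefore subdividing a polygon does not change the framed pair $(U,\Phi)$, up to isomorphism.

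\begin{proposition}\label{prop: almost}
Let $\mathcal F\subset\Mod(\Sigma)$ be finite and let $\varepsilon>0$. We can choose $P$, $\tau$, $X$ and $X'$ such that $\EE\dim U_{a_0}\le6K$ and, with probability at least $1-\varepsilon$:
\begin{enumerate}
\item the framed pairs $(U,\Phi)$ given by $\tau$ and by $\phi\tau$ are defined and isomorphic for all $\phi\in\mathcal F$;
\item $\ker\Phi\perp V_\Sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take a trivalent spine of $\Sigma$, and draw two parallel dual arcs across each edge, with all endpoints distinct. They cut $\Sigma$ into one strip for each edge and one disc for each vertex. Call such a decomposition \emph{standard}.

If $P$ is large, any two standard decompositions are related by subdivisions of polygons and their inverses. Indeed, an endpoint is moved to an adjacent unused point of $P$ by adding the new arc and removing the old one. A Whitehead move is performed by merging a strip with its two neighboring discs and subdividing again. Any two trivalent spines are related by Whitehead moves \cite{Hatcher}. So we obtain (1) by taking $\tau$ standard and including in $\mathcal S$ all the arcs in finitely many sequences of such moves.

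For (2), we apply Proposition~\ref{prop: flux} twice. First take the interior arcs $A_1$ of a standard decomposition, and let $P_1$ be the set of their endpoints. Choose a set $P_2$ consisting of one point in each component of $\partial\Sigma\setminus P_1$. Proposition~\ref{prop: flux} gives surfaces $X_1\subset X_1'$, and we may assume that their bands meet $\Sigma$ only near $P_2$. With probability at least $1-\varepsilon/2$, its two conclusions give
\begin{equation}\label{eq: span}
V_\Sigma\subset V_B+\sum_{a\in A_1}V_{Y_a},\qquad Y_a=X_1'\setminus(A_1-a).
\end{equation}
The intersection $Y_a\cap\Sigma$ is a union of discs, each containing at least two points of $P_2$. Shrink each disc to a neighborhood of a path through these points, in their cyclic order. After this isotopy, $Y_a\cap\Sigma$ is a thin neighborhood of a forest $A_a$ with vertex set $P_2$.

Now choose $P\supset P_2$ with many points in each component of $\partial\Sigma\setminus P_2$. Every arc of $A_a$ that is not parallel to the boundary belongs to a standard decomposition. Include in $\mathcal S$ the forests $A_a$, these decompositions, and moves relating them to $\tau$. Apply Proposition~\ref{prop: flux} with $\varepsilon/2$, attaching the new bands away from the old ones, and embed $X'\cup X_1'$ generically.

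Let $v\in\ker\Phi$. A cycle on a graph with zero homology class is zero, so $v$ has zero flux across every arc of $A_a$. Hence $v\in V_B+V_{X'\setminus A_a}$. The surfaces $X'\setminus A_a$ and $Y_a$ are disjoint, and their union has connected complement. By \eqref{eq: disjoint}, $v\perp V_{Y_a}$ for every $a$, and also $v\perp V_B$. Now \eqref{eq: span} gives $v\perp V_\Sigma$.
\end{proof}

\subsection{Finishing the proof of Theorem~\ref{thm: neutral}}

We restore the translate $\psi$ to the notation. Let $\mathcal D_\psi$ be the set of isomorphism classes of pairs $(U,\Phi)$, where $U$ is a $\QQ$-local system on $\Sigma$ framed by the space $U_{a_0}$ attached to $\psi$, and $\Phi\colon V_{\psi\Sigma}\to H_1(\Sigma;U)$ is linear. An element $\gamma\in\Gamma$ gives a bijection $\mathcal D_\psi\to\mathcal D_{\gamma\psi}$ through $\rho(\gamma)$. An element $\phi\in\Mod(\Sigma)$ fixes $B$, $X$, $X'$ and $a_0$, so pullback by $\phi$ gives a bijection $\mathcal D_\psi\to\mathcal D_{\psi\phi}$. These operations commute. Hence $\Mod(\Sigma)$ acts on the right on
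\[\mathcal D=\Gamma\backslash\bigsqcup_\psi\mathcal D_\psi,\]
compatibly with the projection $\mathcal D\to\Omega$.

By Proposition~\ref{prop: T}, $\Mod(\Sigma)$ has a finite Kazhdan set $\mathcal F$. Apply Proposition~\ref{prop: almost} to it. Let $\Omega_0\subset\Omega$ be the set on which its conclusions hold and $\dim U_{a_0}\le12K$. By Markov's inequality, $|\Omega_0|\ge(\frac12-\varepsilon)|\Omega|$. The decomposition $\tau$ defines a section $s\colon\Omega_0\to\mathcal D$. For each $\phi\in\mathcal F$, conclusion (1) shows that
\[s(\psi\phi)=s(\psi)\phi\]
for all but at most $\varepsilon|\Omega|$ elements of $\Omega_0$. So the characteristic function of $s(\Omega_0)$ is almost invariant in $\ell^2(\mathcal D)$. If $\varepsilon$ is small in terms of the Kazhdan constant, this function is not orthogonal to the invariant vectors. Therefore some $s(\psi)=(U,\Phi)$ has a finite orbit. Replace $\Sigma$ by $\psi\Sigma$.

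The local system $U$ has a finite mapping class group orbit, and its rank is at most $12K<\sqrt{k_2+1}$. By Theorem~\ref{thm: LL}, it is a coefficient system. The group $\Gamma_\Sigma$ acts trivially on $U_{a_0}$, because $V_\Sigma\subset K_{a_0}$. So the finiteness of the orbit says that $\Phi$ is equivariant, where mapping classes act on $H_1(\Sigma;U)$ by the lifts that preserve the framing. By conclusion (2) and Lemma~\ref{lem: orthogonal}, $\Vb_\Sigma$ is a subquotient of $H_1(\Sigma;U)$.

By the choice of $k_2$, the system $U$ is trivial on a subtail $T$ of genus $k_1$. Every nontrivial composition factor of $H_1(\Sigma;U)$ under $\Gamma_T$ is isomorphic to $H_1(T;\QQ)$. Thus $T$ is neutral, contrary to the choice of our sequence. \qed

\section{Rigidity of period maps on finite covers}\label{sec: 4}

In this section, we show that one neutral tail determines the whole family. Throughout, $g$ is large in terms of $K$.

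\subsection{The complement of a neutral tail}

\begin{proposition}\label{prop: complement}
Let $\Sigma$ be a neutral tail. There is a coefficient system $U$ on $S$, trivial on $\Sigma$ and of rank at most $2K$, such that
\[\Vb_{\Sigma^c}\cong H(\Sigma^c,U).\]
\end{proposition}

\begin{proof}
Write $\Sigma$ as the boundary connected sum of a tail $T_{12}$ of genus $2k_0+1$ and a tail $T_3$ of genus $k_0$. In $T_{12}$, choose disjoint homologous nonseparating curves $\gamma_1,\gamma,\gamma_2$ such that $\gamma\cup\gamma_i$ bounds a subsurface $T_i$ of genus $k_0$, with $T_1$ and $T_2$ on opposite sides of $\gamma$. Let $S_0=(T_1\cup T_2)^c$, with nodes $x_1,x_2$ corresponding to $\gamma_1,\gamma_2$. Let $\widehat S_0$ be the marked surface obtained by forgetting these two nodes.

Put $W=W_{\{\gamma,\gamma_1,\gamma_2\}}$ and $V'=W^\perp/W$. For $w\in V$, let $z_w(t)$ be the class of $w$ in
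\[V_\CC/(E_t+W_\CC)\cong V'_\CC/E'_t.\]
A fixed real Lagrangian of $V'$ trivializes these quotients, so $z_w$ is a vector-valued holomorphic function. By (D2), it extends to the strata. If $\phi\in\Gamma$ preserves the three curves and acts trivially on $V'$, then
\begin{equation}\label{eq: periods}
z_w(\phi t)=z_w(t)-\nu_w(\phi)\bmod E'_t,\qquad \nu_w(\phi)=\rho(\phi)w-w\in V'.
\end{equation}
We pinch $\gamma$ once and for all, so that each $T_i$ has one boundary circle and one marked point. When we pinch $\gamma_i$, we always use a fixed symmetric point of $\Teich(T_i)$.

\step{Step 1: The abelian variety does not depend on $x_1,x_2$.}
The group $\Br(T_i)$ acts unipotently on $H_1(\Sigma;\QQ)$. Since $\Sigma$ is neutral, a finite-index subgroup of it acts unipotently on $V$. It is normal in $\Mod(T_i)$, which acts semisimply on $V'$, so it acts trivially on $V'$. By Lemma~\ref{lem: obstruction}(1), once $\gamma_i$ is pinched, $E'_t$ does not depend on $x_i$.

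Fix a point of $\Teich(\widehat S_0)$, given by a curve $C$, and let $C^\circ$ be the complement of its marked points. Over this point $E'_t=E'$ is constant. So the kernel $\Lambda$ of $\Gamma_{S_0}\to\Mod(\widehat S_0)$ acts trivially on $V'$, and $\nu_w\colon\Lambda\to V'$ is a $\Gamma_{S_0}$-equivariant homomorphism. Modulo twists about $\gamma_1$ and $\gamma_2$, the group $\Lambda$ is the fundamental group of a finite cover $Y$ of the configuration space of two points $(x_1,x_2)$ in $C^\circ$. By \eqref{eq: periods}, $dz_w$ is a holomorphic $1$-form on $Y$ with periods $-\nu_w$.

\step{Step 2: Separating the variables.}
Pinch $\gamma_1$ but not $\gamma_2$, and replace $x_1$ by two nearby marked points $x_1',x_1''$. The two forgetful maps define a holomorphic function $z_w(x_1')-z_w(x_1'')$ on the resulting Teichm\"uller space. By Step~1, the subspace $E'_t$ is the same for both terms. Hence, by \eqref{eq: periods}, the difference is invariant under a finite-index subgroup of $\Br(T_2)$. By Lemma~\ref{lem: obstruction}(1), once $\gamma_2$ is pinched it does not depend on $x_2$. Thus
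\[\partial_{x_1}\partial_{x_2}z_w=0\quad\text{on }Y.\]

Each of the forms $\partial_{x_i}z_w\,dx_i$ therefore descends to the finite unramified cover of $C^\circ$ that parametrizes components of the fibers of $x_i\colon Y\to C^\circ$. Let $\widetilde C\to C$ be a Galois cover with group $G$, branched only at the marked points, that dominates both. After replacing $Y$ by a finite cover, we obtain a finite unramified map
\[(p_1,p_2)\colon Y\longrightarrow Y_0\subset\widetilde C\times\widetilde C,\]
where $Y_0$ is the complement of the graphs of the elements of $G$ and of finitely many horizontal and vertical fibers.

The two forms are holomorphic on all of $\widetilde C$. Indeed, when $x_i$ approaches a marked point, a power of the twist about the pinched curve lies in $\Lambda$, so $z_w$ extends by (D3) and (D2). Consequently
\[\nu_w=\nu'\circ p_{1*}+\nu''\circ p_{2*},\]
where $\nu',\nu''\colon H_1(\widetilde C;\QQ)\to V'$ are morphisms of Hodge structures.

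From now on, let $w\in V_{T_{12}}$. The mapping classes that push $x_1$ and $x_2$ together lie in $\Mod(T_{12}^c)$, so $\nu_w$ vanishes on them by Lemma~\ref{lem: orthogonal}. After composing $p_2$ with an element of $G$, these loops run along the diagonal of $\widetilde C\times\widetilde C$ and span its rational homology. Hence $\nu''=-\nu'$.

\step{Step 3: The image of $\nu_w$ comes from a coefficient system.}
For $\phi\in\Lambda$, put $c(\phi)=\omega(w,\rho(\phi)w)$. Then
\[c(\phi\phi')=c(\phi)+c(\phi')-\omega\big(\nu_w(\phi),\nu_w(\phi')\big).\]
So the contracted cup product $\omega_*(\nu_w\cup\nu_w)$ vanishes in $H^2(\Lambda;\QQ)$. In $H^2(Y;\QQ)$ it is therefore a combination of the Euler classes of the tangent lines at $x_1$ and $x_2$. Pullback from $Y_0$ to $Y$ is injective, and the kernel of restriction from $H^2(\widetilde C\times\widetilde C;\QQ)$ to $Y_0$ is spanned by the classes of the removed curves. So on $\widetilde C\times\widetilde C$, the cup product is a combination of fibers and graphs of elements of $G$.

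Taking the component in $H^1\otimes H^1$, we find $e\in\QQ[G]$ such that
\[\omega(\nu'x,\nu'y)=\langle x,ey\rangle,\qquad x,y\in H_1(\widetilde C;\QQ),\]
where $\langle\,,\rangle$ is the intersection form. The image of $\nu'$ is a Hodge substructure, so $\omega$ is nondegenerate on it. Hence $\ker\nu'=\ker e$, and we obtain an equivariant isomorphism
\[\im\nu'\cong eH_1(\widetilde C;\QQ)=H(\widehat S_0,U_w),\]
where $U_w$ is the coefficient system given by the $G$-module $e\QQ[G]$. By \eqref{eq: dimension}, $\rk U_w\le2K$.

Let $I\subset V'$ be the sum of these images over all $w\in V_{T_{12}}$. It is a subfamily, since $C$ was arbitrary. By Corollary~\ref{cor: faithful}, each of its irreducible constituents comes from a coefficient system. So $I\cong H(\widehat S_0,U)$ for some $U$, and again $\rk U\le2K$.

\step{Step 4: There are no other constituents.}
Suppose that the family $I^\perp\subset V'$ on $S_0$ is nonconstant. By Proposition~\ref{prop: active}, $\fg_{T_3}I^\perp$ is not isotropic. So there is $v\in V_{T_3}$ whose class in $V'$ is orthogonal to $I$, and which is not orthogonal to $V_{T_3}$.

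By Lemma~\ref{lem: orthogonal}, pairings in $V_\Sigma$ can be computed in $\Vb_\Sigma=H_1(\Sigma;\QQ)^r$. There $v$ has nonzero image in $H_1(T_3;\QQ)^r$, and $V_{T_{12}}$ maps onto $H_1(T_{12};\QQ)^r$. Pushing $x_1$ along a loop $\alpha$ in $T_3$ sends a class $y\in H_1(T_{12};\QQ)$ to $y\pm\langle y,\gamma\rangle[\alpha]$, modulo $[\gamma]$. So the vectors $\rho(\phi)w-w$ obtained from such pushes span $H_1(T_3;\QQ)^r$, modulo vectors orthogonal to $v$. They are all orthogonal to $v$, since their classes lie in $I$. This contradicts the nondegeneracy of the form on $H_1(T_3;\QQ)^r$.

Thus $\Vb_{S_0}\cong H(\widehat S_0,U)$. Restricting to $T_3$, we see that $H(T_3,U)$ is a sum of copies of $H_1(T_3;\QQ)$. By Corollary~\ref{cor: faithful}, $U$ is trivial on $T_3$. Hence $U|_{\Sigma^c}$ extends trivially over $\Sigma$, and restricting to $\Sigma^c$ proves the proposition.
\end{proof}

\subsection{Gluing}

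\begin{theorem}\label{thm: main}
Let $g$ be sufficiently large in terms of $K$, and let $V$ be a family on $S$ with $\dim V\le2Kg$. Then there is a coefficient system $U$ on $S$ such that, over a finite cover of $\cM_{g,n}$, the variation of Hodge structure $V$ is the direct sum of $H(S,U)$ and a constant variation.
\end{theorem}

An isomorphism of rational variations gives an isogeny of abelian schemes \cite[4.4.3]{Deligne}, so this proves Theorem~\ref{thm: A}. The connectivity argument in Step~1 is of the kind used by Putman \cite{Putman} for complexes of vanishing subsurfaces.

\begin{proof}
\step{Step 1: The graph of neutral tails.}
By Theorem~\ref{thm: neutral}, there is a neutral tail. By Proposition~\ref{prop: complement} and the choice of $k_2$, every tail of genus $k_2$ disjoint from a neutral tail contains a neutral tail. By Lemma~\ref{lem: connected}, every tail of genus $k_2$ contains one.

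Let $\mathcal G$ be the graph of neutral tails, with edges given by disjointness. Choosing a neutral tail inside each term of a sequence from Lemma~\ref{lem: connected} shows that $\mathcal G$ is connected. The same argument in $T^c$ shows that the link of each vertex $T$ is connected. Therefore any two edges of $\mathcal G$ are joined by a chain of triangles.

\step{Step 2: The boundary twists act trivially.}
Let $T,T'$ be adjacent, and let $U$ be the coefficient system given by Proposition~\ref{prop: complement} for $T$. Since $H(T',U)\cong\Vb_{T'}$, Corollary~\ref{cor: faithful} shows that $U$ is trivial on $T'$. So the twist about $\partial T'$ acts trivially on $H(T^c,U)$, and hence on $W_{\partial T}^\perp/W_{\partial T}$. By (D3), $W_{\partial T'}\subset W_{\partial T}$.

By symmetry and connectivity, $W=W_{\partial T}$ is independent of $T$, and hence $\Gamma$-invariant. The operator $N_{\partial T}$ is zero on $W$ and on $V/W$. As $\rho$ is semisimple, $N_{\partial T}=0$. By (D2), $V$ is the direct sum of $V_{T^c}\cong H(T^c,U)$ and a trivial representation of $\Gamma_{T^c}$.

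\step{Step 3: Gluing the models.}
Let $Y$ be the complement of one, two or three disjoint neutral tails. A \emph{model} on $Y$ is a coefficient system $U$ on $S$, trivial on those tails, together with an equivariant isomorphism
\[\iota\colon H(Y,U)\longrightarrow V_Y.\]
By Step~2, models exist and restrict to smaller $Y$. By Corollary~\ref{cor: faithful}, a model is unique up to a unique isomorphism of coefficient systems. By the same corollary, $\iota^*\omega$ is induced by a flat bilinear form $s$ on $U$. Applying (D1) to a nonseparating curve in a neutral tail inside $Y$ shows that $s$ is positive definite.

For an edge $\{T,T'\}$, the models on $T^c$ and $T'^c$ agree on $Y=T^c\cap T'^c$. They therefore have the same $(U,s)$, and they combine to an isometric embedding
\[\iota\colon H(S,U)=H(T,U)\oplus H(Y,U)\oplus H(T',U)\longrightarrow V.\]
For a triangle, identify the three coefficient systems by restricting the three models to the complement of all three tails. By uniqueness, the models then agree on the pairwise intersections. So the three edges give the same triple $(U,s,\iota)$. By Step~1, all edges give the same triple, up to isomorphism.

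\step{Step 4: Finishing the proof.}
The group $\Gamma$ acts on $\mathcal G$ and carries models to models. So it preserves the isomorphism class of $(U,s,\iota)$. After shrinking $\Gamma$ so that it acts on $H(S,U)$, the orbit of $\iota$ in $\Hom(H(S,U),V)$ consists of maps $\iota\circ\chi$, where $\chi$ is an automorphism of $U$ preserving $s$. This orbit is bounded and lies in a lattice. Hence it is finite, and $\iota$ is equivariant.

By the theorem of the fixed part, the Hodge components of $\iota$ are flat. Each complex constituent of $H(S,U)$ is irreducible by Theorem~\ref{thm: LLS}, and both of its Hodge numbers are at least $g-1$. A flat map of type $(1,-1)$ or $(-1,1)$ has a nonzero kernel on each constituent, and so vanishes. Thus $\iota$ is a morphism of variations of Hodge structure. Its image contains $V_T$ for a neutral tail $T$, so $\Gamma_T$ acts trivially on the orthogonal complement. By Proposition~\ref{prop: active}, the complement is constant.
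\end{proof}

\subsection{Maps to $\cA_h$ for $h<2g-2$}

\begin{corollary}\label{cor: small}
Let $g\ge g_0(2)$, let $M$ be a finite cover of $\cM_g$, and let $F\colon M\to\cA_h$ be holomorphic and nonconstant, with $h<2g-2$. Over a further finite cover, the family is isogenous to the product of a constant abelian variety with one of the following:
\begin{enumerate}
\item the Jacobian, in which case $h\ge g$;
\item the Prym variety of a nonzero class $\eta\in H^1(S_g;\ZZ/2\ZZ)$ fixed by $\pi_1^{\mathrm{orb}}(M)$, in which case $h\ge g-1$.
\end{enumerate}
For an odd prime $p$, only \textup{(1)} occurs on the moduli space $R_g^{(p)}$ of unbranched cyclic $p$-fold covers, with either of the two orbifold structures of \cite{Zhong}.
\end{corollary}

\begin{proof}
By \eqref{eq: dimension}, the system $U$ in Theorem~\ref{thm: main} has rank $1$. So it is a character $\eta$ with values in $\{\pm1\}$. By Corollary~\ref{cor: faithful}, $\eta$ is determined by the restriction of $V$ to any finite-index subgroup. It is therefore fixed by $\pi_1^{\mathrm{orb}}(M)$.

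Both orbifold structures on $R_g^{(p)}$ are finitely covered by finite covers of $\cM_g$, so the same argument applies to them. In both cases the orbifold fundamental group surjects onto $\Sp_{2g}(\ZZ/2\ZZ)$, which forces $\eta=0$.
\end{proof}

\begin{remark}\label{rmk: isogeny}
There is a nonconstant holomorphic map $R_g^{(3)}\to\cA_{g+1}$ that is not a product. Let $\Gamma$ be the stabilizer of the class of a nonseparating curve $\beta$ modulo $3$, and let
\[L=\{x\in H_1(S_g;\ZZ):\langle x,\beta\rangle\in3\ZZ\}.\]
This lattice defines a family $J'$ isogenous to the Jacobian, whose polarization has kernel $L^*/L\cong(\ZZ/3\ZZ)^2$. The group $\Gamma$ acts on this kernel through a unipotent group of order $3$. The group $\mu_3$ acts in the same way on $E[3]$, where $E=\CC/\ZZ[\zeta_3]$.

Give $E$ three times its principal polarization, and choose an anti-symplectic isomorphism $L^*/L\to E[3]$ that matches the fixed lines. It is equivariant for a character $\Gamma\to\mu_3$. The quotient of $J'\times E$ by its graph is principally polarized, and defines a holomorphic map of orbifolds $R_g^{(3)}\to\cA_{g+1}$. For a very general curve, $J'$ is simple, so the only elliptic curve in the quotient is $E$. The polarization has degree $3$ on $E$, so the quotient is not a product of principally polarized abelian varieties.
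\end{remark}

\end{document}
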